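# Decoupling and sharp local smoothing in noncommutative $L_p$ spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp $\ell^p$ decoupling theorem for functions with values in an arbitrary semifinite noncommutative $L_p$ space, in every dimension and for every signature. The proof uses no multilinear estimate and loses only $\exp(C(\log N)^{2/3})$. We deduce the sharp local smoothing estimate for the wave equation on quantum Euclidean spaces and quantum tori of every dimension $n$, for $p\ge 2(n+1)/(n-1)$, together with the sharp maximal Bochner–Riesz theorem in that range. We also show that the critical regularity in the operator-valued form of Carleson's Schrödinger problem is $1/2$ for all $n\ge2$, whereas the scalar value is $n/(2n+2)$.

## 1. Introduction

### Previous results

Hong, Lai and Wang [HLW1] proved the Stein–Tomas theorem on the quantum Euclidean spaces $\mathcal R^n_\theta$. They named local smoothing and Schrödinger maximal inequalities as the next goals. They also asked whether the later developments of restriction theory, including Bourgain–Demeter decoupling, have noncommutative versions. The obstacle is that their proofs rely on the geometry of points and tubes.

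*Scalar theory.* Decoupling was introduced by Wolff [W] and proved in sharp form by Bourgain and Demeter [BD1, BD2]. A proof of the local smoothing conjecture in all dimensions is given in [OAI]. The threshold in Carleson's problem is $n/(2n+2)$ [B, DGL, DZ].

*Bounded frequencies.* For fixed nondegenerate $\theta$ and a fixed bounded frequency set, quantum restriction and decoupling are equivalent to the scalar statements [LS, Mü, Sa]. The constants depend on the size of the set, so this does not yield sharp high-frequency estimates.

*Dimension two.* Lai [L1] proved the sharp noncommutative Bochner–Riesz theorem. Hong, Lai and Wang [HLW2] obtained partial local smoothing, and Lai and Liu [LL] obtained the sharp range.

*Dimension $n\ge3$.* To my knowledge, no noncommutative estimate for the wave equation improves on the fixed-time loss $(n-1)|\frac12-\frac1p|$. The Bochner–Riesz theorem of Chen, Xu and Yin [CXY] requires an order above the same number. See [L2] for the endpoint $p=1$.

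### New results

Throughout, $\mathcal M$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$, and $e(t)=e^{2\pi it}$. No constant depends on $\mathcal M$. Put
$$E(N)=C\exp\big(C(\log N)^{2/3}\big),$$
where $C$ may change from line to line.

**Theorem A (decoupling).** *Let $Q$ be a nondegenerate real quadratic form on $\mathbb R^m$. Let $p=2(m+2)/m$, let $C_0\ge1$, and let $N\ge2$ be an integer. For $k\in\mathbb Z^m$ with $|k|_\infty\le N$, let $F_k\in L_p(\mathbb R^{m+1};L_p(\mathcal M))$ have Fourier support in*
$$\{(\xi,\eta):\ |\xi-k/N|_\infty\le C_0/N,\ \ |\eta-Q(\xi)|\le C_0/N^2\}.$$
*Then, with $C=C(Q,C_0)$,*
$$\Big\|\sum_kF_k\Big\|_p\le E(N)\,N^{m(\frac12-\frac1p)}\Big(\sum_k\|F_k\|_p^p\Big)^{1/p}.$$

The exponent $p$ and the power of $N$ are optimal already for scalars [BD2]. Polylogarithmic losses are known for the scalar parabola [GMW]. For $m\ge2$, I do not know an earlier loss as small as $E(N)$, even when $\mathcal M=\mathbb C$.

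Next, let $\alpha$ be a pointwise weak\*-continuous action of $\mathbb R^n$ on $\mathcal M$ by trace-preserving automorphisms. Define Fourier multipliers on $L_2(\mathcal M)$ by the spectral theorem, so that
$$\mu(D)x=\int\check\mu(y)\,\alpha_{-y}x\,dy\qquad\text{when }\check\mu\in L_1.$$
This covers operator-valued functions on $\mathbb R^n$, quantum tori, and $\mathcal R_\theta^n$. In the last case $\mu(D)U_\theta(g)=U_\theta(\mu g)$. Set
$$p_n=\frac{2(n+1)}{n-1},\qquad \sigma(p)=\frac{n-1}2-\frac np .$$

**Theorem B (local smoothing).** *Let $n\ge2$, $p_n\le p<\infty$ and $s>\sigma(p)$. For every action $\alpha$,*
$$\Big(\int_{-1}^1\big\|e(t|D|)(1+|D|^2)^{-s/2}x\big\|_p^p\,dt\Big)^{1/p}\le C_{n,p,s}\|x\|_p .$$

This gains $1/p-\varepsilon$ derivatives over the fixed-time estimate, uniformly in $\theta$. It is new for $n\ge3$.

**Corollary C (Bochner–Riesz means).** *Let $n\ge2$, $p_n\le p<\infty$, $\delta>\sigma(p)$ and $B_R^\delta=(1-|D|^2/R^2)_+^\delta$. For each self-adjoint $x\in L_p(\mathcal M)$ there is $a\ge0$ with*
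$$-a\le B_R^\delta x\le a\quad\text{for all }R>0,\qquad \|a\|_p\le C_{n,p,\delta}\|x\|_p.$$
*In particular, the $B_R^\delta$ are uniformly bounded on $L_p$ and on $L_{p'}$.*

In both statements $\sigma(p)$ cannot be lowered, by the classical examples at $\theta=0$.

Recall that $x_t\to x$ *bilaterally almost uniformly* (b.a.u.) if there are projections $P$, with $1-P$ of arbitrarily small trace, such that $\|P(x_t-x)P\|_\infty\to0$. Let $\mathbb B$ be the unit ball of $\mathbb R^n$.

**Theorem D (Carleson's problem).** *Let $n\ge2$. If $s>1/2$, then for every $\mathcal M$ and every $f\in H^s(\mathbb R^n;L_2(\mathcal M))$ we have $e^{it\Delta}f\to f$ b.a.u. in $L_\infty(\mathbb B)\bar\otimes\mathcal M$ as $t\to0$. For every $s<1/2$ this statement is false.*

I do not obtain sharp local smoothing for $2<p<p_n$, nor the $\ell^2$ form of decoupling, nor the endpoint in Theorem D.

### The method

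The square function route to local smoothing is unavailable here. Let $m\ge2$, let $e_{jk}$ be the $N\times N$ matrix units, and consider the waves
$$F_{jk}=e\big(jx_1+kx_2+(j^2+k^2)t\big)\,e_{jk}.$$
Their sum has rank one and $S_p$ norm $N$. Their row and column square functions both have norm $N^{1/2+1/p}$. So the operator-valued reverse square function estimate for the paraboloid fails by a power for every $p>2$.

We instead regard $\hat f(x-y)$ as the kernel of an operator, as in Fourier–Schur transference [NR]. Up to unitary factors, the Schrödinger flow becomes multiplication of the kernel by $e(t\,x\cdot y)$. Rows and columns can now be localized at *different* scales.

A Strichartz inequality bounds the norm of a block by the geometric mean of two quantities, obtained by refining either its rows or its columns. Iterating this produces a random walk on pairs of scales. The walk ends close to the pair at which both scales equal the decoupling scale.

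We use Hölder's inequality, duality and complex interpolation for noncommutative $L_p$ spaces freely [PX]. For orthogonal projections $P_i$ and $p\ge2$, interpolation between $p=2$ and $p=\infty$ gives
$$\sum_i\|P_iA\|_p^p\le\|A\|_p^p,\qquad \sum_i\|AP_i\|_p^p\le\|A\|_p^p.\tag{1}$$

In Sections 2–4 we fix
$$p=\frac{2(m+2)}m,\qquad q=p',\qquad \gamma=1-\frac2p=\frac2{m+2}.$$
Thus $m(\frac12-\frac1p)=m\gamma/2=2/p$.

## 2. A Strichartz inequality for matrices

Let $K\ge2$ be an integer, and let $i,j$ range over $\{0,\dots,K-1\}^m$. Let $(P_i)$ and $(Q_j)$ be two families of orthogonal projections in a semifinite algebra $\mathcal N$. For $A=\sum_{i,j}P_iAQ_j\in L_p(\mathcal N)$ put
$$U_sA=\sum_{i,j}e(s\,i\cdot j/K)\,P_iAQ_j,$$
$$r(A)=\Big(\sum_i\|P_iA\|_p^p\Big)^{1/p},\qquad c(A)=\Big(\sum_j\|AQ_j\|_p^p\Big)^{1/p}.$$

**Lemma 1.** $\displaystyle\Big(\int_0^1\|U_sA\|_p^p\,ds\Big)^{1/p}\le C_mK^{1/p}\,r(A)^{1/2}c(A)^{1/2}.$

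The proof combines Stein's analytic $TT^*$ argument with two-sided weights, of the kind underlying Pisier's operator Hilbert space [P].

*Proof.* Replacing $A$ by the matrix $(P_iAQ_j)_{i,j}$ changes none of the norms. Approximate its entries by bounded elements of a corner of finite trace. We may thus assume that $\tau(1)<\infty$, $A\in\mathcal N$ and $\sum P_i=\sum Q_j=1$. Then $U_s$ is a unitary group on $L_2(\mathcal N)$, with inner product $\langle a,b\rangle=\tau(a^*b)$.

**Step 1: weights.** Let $s\mapsto B_s\in\mathcal N$ be a step function on $[0,1]$ with $\int\|B_s\|_q^q\,ds=1$. By duality it suffices to bound $\int\langle B_s,U_sA\rangle ds$.

Write $B_s=v_s|B_s|$ for the polar decomposition, and put $L_s=|B_s^*|^{q/2}$ and $R_s=|B_s|^{q/2}$. Define
$$\rho_i=P_i\Big(\int L_s^2\,ds\Big)P_i,\qquad \rho=\sum_i\rho_i+\frac1{\tau(1)},$$
$$\nu_j=Q_j\Big(\int R_s^2\,ds\Big)Q_j,\qquad \nu=\sum_j\nu_j+\frac1{\tau(1)}.$$
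The operators $\rho$ and $\nu$ are positive and invertible, and each has trace $2$. Left multiplication by powers of $\rho$ and right multiplication by powers of $\nu$ commute with $U_s$. We have
$$\int\langle B_s,U_sA\rangle ds=\langle h,\rho^{\gamma/4}A\nu^{\gamma/4}\rangle,\qquad h=\rho^{-\gamma/4}\Big(\int U_{-s}B_s\,ds\Big)\nu^{-\gamma/4}.$$

By Cauchy–Schwarz,
$$\|\rho^{\gamma/4}A\nu^{\gamma/4}\|_2^2\le\|\rho^{\gamma/2}A\|_2\,\|A\nu^{\gamma/2}\|_2.$$
Since $\rho$ commutes with each $P_i$ and $\gamma+2/p=1$, Hölder's inequality gives
$$\|\rho^{\gamma/2}A\|_2^2=\tau\Big(\rho^\gamma\sum_iP_iAA^*P_i\Big)\le2^\gamma r(A)^2.$$
Likewise $\|A\nu^{\gamma/2}\|_2^2\le2^\gamma c(A)^2$. It remains to prove that $\|h\|_2^2\lesssim K^{2/p}$.

**Step 2: an analytic family.** For $0\le\operatorname{Re}z\le1$ put
$$B_s(z)=v_s|B_s|^{q(1+z)/2},\qquad k_z(s)=\frac z\gamma\,e^{z^2-\gamma^2}\big(|s|+K^{-1}\big)^{z/\gamma-1}\,1_{|s|\le1},$$
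$$\Psi(z)=\iint k_z(s-t)\,\tau\Big(B_s(\bar z)^*\,\rho^{-z/2}\,\big(U_{s-t}B_t(z)\big)\,\nu^{-z/2}\Big)\,ds\,dt.$$
The function $\Psi$ is bounded and continuous on the strip and analytic inside it. Since $B_s(\gamma)=B_s$ and $k_\gamma=1$ on $[-1,1]$, we have $\Psi(\gamma)=\|h\|_2^2$.

**Step 3: the line $\operatorname{Re}z=0$.** Here the trace in $\Psi$ equals
$$\big\langle U_{-s}B_s(\bar z),\ U_{-t}\big(\rho^{-z/2}B_t(z)\nu^{-z/2}\big)\big\rangle .$$
Both arguments have norm one in $L_2([0,1];L_2(\mathcal N))$. By Plancherel's theorem, $|\Psi(z)|\le\|\hat k_z\|_\infty$.

For real $w$ and $\lambda$ we have, uniformly in $K$,
$$\Big|\int_0^1 iw\,(s+K^{-1})^{iw-1}e^{-i\lambda s}\,ds\Big|\lesssim(1+|w|)^2.$$
To see this, split the integral at $s_0=\min(1,1/|\lambda|)$. On $[0,s_0]$, replace $e^{-i\lambda s}$ by $1$, with error at most $|w|$, and integrate exactly. On $[s_0,1]$, integrate by parts once.

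The Gaussian factor in $k_z$ absorbs the growth in $w$. Hence $|\Psi(z)|\lesssim1$.

**Step 4: the line $\operatorname{Re}z=1$.** Here $B_t(z)=L_tw_tR_t$ and $B_s(\bar z)^*=R_sw_s'L_s$, where $w_t$ and $w_s'$ are contractions. The trace in $\Psi$ equals
$$\sum_{i,j}e\big((s-t)\,i\cdot j/K\big)\,\tau(w_s'X_iw_tY_j),\qquad X_i=L_s\rho^{-z/2}P_iL_t,\quad Y_j=R_tQ_j\nu^{-z/2}R_s.$$
Its modulus is at most
$$\kappa(s-t)\Big(\sum_i\|X_i\|_2^2\Big)^{1/2}\Big(\sum_j\|Y_j\|_2^2\Big)^{1/2},$$
where $\kappa(s)$ is the operator norm of the scalar matrix $(e(s\,i\cdot j/K))_{i,j}$.

Suppose first that $m=1$ and $0<|s|\le1$. The points $si/K$ are $|s|/K$-separated modulo $1$, so the large sieve inequality [MV] gives $\kappa(s)^2\le K+K/|s|$. Trivially, $\kappa(s)\le K$. Taking tensor powers, we get for every $m$
$$\kappa(s)\le\Big(\frac{4K}{|s|+K^{-1}}\Big)^{m/2}.$$
Since $1/\gamma-1=m/2$, it follows that $|k_z(s)|\,\kappa(s)\lesssim K^{m/2}$.

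By the definition of $\rho_i$, which commutes with $\rho$,
$$\iint\sum_i\|X_i\|_2^2\,ds\,dt=\sum_i\tau\big(\rho_i\rho^{-z/2}\rho_i\rho^{-\bar z/2}\big)=\sum_i\tau(\rho_i^2\rho^{-1})\le1.$$
The same bound holds for the $Y_j$. By Cauchy–Schwarz, $|\Psi(z)|\lesssim K^{m/2}$.

The three lines theorem now gives $\Psi(\gamma)\lesssim K^{m\gamma/2}=K^{2/p}$. ∎

## 3. The random walk

Let $\mathcal N=B(L_2(\mathbb R^m))\bar\otimes\mathcal M$. We think of its elements as kernels $A(x,y)$, and write $P_I$ for multiplication by $1_I$.

Suppose $\phi(x,y)=\sum_kf_k(x)g_k(y)$. Multiplying kernels by $\phi$ is the map $A\mapsto\sum_k f_kAg_k$. Its norm on $L_p(\mathcal N)$ is at most $\sum_k\|f_k\|_\infty\|g_k\|_\infty$. It commutes with left and right multiplication by every $P_I$.

For kernels with bounded support, let $S_t$ be multiplication by $e(t\,x\cdot y)$. It has the above form by Taylor expansion.

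**Theorem 2.** *Let $A\in L_p(\mathcal N)$ be supported in $X\times Y$, where $X$ and $Y$ are cubes with integer vertices and side at most $N$, with $N\ge2$. Then*
$$\Big(\int_0^1\|S_tA\|_p^p\,dt\Big)^{1/p}\le E(N)\,N^{2/p}\Big(\sum_{I,J}\|P_IAP_J\|_p^p\Big)^{1/p},$$
*where $I$ and $J$ run over the unit lattice cubes.*

*Proof.* Translating $x$ and $y$ changes $S_tA$ only by unitary factors on the left and right. Put
$$\ell=\lceil(\log N)^{2/3}\rceil,\qquad K=\lceil N^{1/\ell}\rceil,\qquad\text{so that}\quad N\le K^\ell\le2^\ell N.$$
We may assume $X=Y=[0,K^\ell)^m$.

For an integer $a\le\ell$, possibly negative, let $\mathcal D_a$ be the partition of $X$ into cubes of side $K^a$. Define
$$\Phi(a,b)^p=\int_0^1\sum_{I\in\mathcal D_a,\ J\in\mathcal D_b}\|P_I(S_tA)P_J\|_p^p\,dt.$$
We must estimate $\Phi(\ell,\ell)$.

**One step.** We claim that, whenever $a+b\ge1$,
$$\Phi(a,b)\le C_mK^{1/p}\,\Phi(a-1,b)^{1/2}\,\Phi(a,b-1)^{1/2}.\tag{2}$$

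Tile $[0,1]$ by intervals of length $T=K^{1-a-b}$. Fix one such interval $[t_0,t_0+T]$. Fix also $I\in\mathcal D_a$ and $J\in\mathcal D_b$, with lower corners $x_I$ and $y_J$. For $s\in[0,1]$ put $A_s=P_I(S_{t_0+Ts}A)P_J$.

Write points of $I$ and $J$ as
$$x=x_I+K^{a-1}(i+u),\qquad y=y_J+K^{b-1}(j+v),$$
with $i,j\in\{0,\dots,K-1\}^m$ and $u,v\in[0,1)^m$. Modulo a function of $x$ and a function of $y$, the phase $Ts\,x\cdot y$ equals
$$\frac sK(i+u)\cdot(j+v)=\frac{s\,i\cdot j}K+s\,\Gamma(x,y),\qquad \Gamma=u\cdot\frac{j+v}K+\frac iK\cdot v.$$
The function $\Gamma$ is a sum of $2m$ products $f(x)g(y)$ with $|f|,|g|\le1$. So multiplication by $\Gamma$ has norm at most $2m$.

Define $U_s$, $r$ and $c$ as in Section 2, using the projections onto the $K^m$ children of $I$ and of $J$. Up to unimodular factors in $x$ and in $y$, which affect none of $\|\cdot\|_p$, $r$, $c$,
$$A_s=U_s\,e(s\Gamma)A_0=\sum_{k\ge0}\frac{(2\pi\sqrt{-1}\,s)^k}{k!}\,U_s\Gamma^kA_0 .$$
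We have $r(\Gamma^kA_0)\le(2m)^kr(A_0)$, and likewise for $c$. Applying Lemma 1 to each term gives
$$\int_0^1\|A_s\|_p^p\,ds\lesssim K\,r(A_0)^{p/2}c(A_0)^{p/2}.$$

On a single row block, $i$ is fixed, so $U_s$ acts as right multiplication by a unitary. Hence $U_s$ preserves $r$, and similarly it preserves $c$. Multiplication by $e(-s\Gamma)$ increases $r$ and $c$ by a factor of at most $e^{4\pi m}$. Therefore $r(A_0)\lesssim r(A_s)$ and $c(A_0)\lesssim c(A_s)$ for all $s\in[0,1]$, and
$$\int_0^1\|A_s\|_p^p\,ds\lesssim K\int_0^1r(A_s)^{p/2}c(A_s)^{p/2}\,ds.$$
Multiply by $T$, sum over $I$, $J$ and the time intervals, and apply Cauchy–Schwarz. This proves (2).

**Iteration.** Apply (2) $2\ell$ times, starting from $(\ell,\ell)$. We obtain
$$\Phi(\ell,\ell)\le C_m^{2\ell}K^{2\ell/p}\prod_{|d|\le\ell}\Phi(d,-d)^{\pi_d},\qquad \pi_d=4^{-\ell}\binom{2\ell}{\ell+d}.$$

For $d\ge0$, split each $I\in\mathcal D_d$ into $K^{md}$ unit cubes by the triangle inequality. Then use (1) to reassemble the cubes $J\in\mathcal D_{-d}$ into unit cubes. Together with the symmetric argument for $d<0$, this gives
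$$\Phi(d,-d)\le K^{m|d|}\,\Phi(0,0).$$

The probability distribution $(\pi_d)$ has mean zero and variance $\ell/2$, so $\sum_d\pi_d|d|\le\sqrt\ell$. Hence
$$\Phi(\ell,\ell)\le C^{\ell}K^{m\sqrt\ell}\,N^{2/p}\,\Phi(0,0).$$
Both $\ell$ and $\sqrt\ell\,\log K$ are $O((\log N)^{2/3})$, so $C^\ell K^{m\sqrt\ell}\le E(N)$.

Finally, consider a product of unit cubes. There, up to unimodular factors, $S_t$ is multiplication by $e(t(x-x_I)\cdot(y-y_J))$, which has norm at most $e^{2\pi m}$. Thus $\Phi(0,0)^p\lesssim\sum_{I,J}\|P_IAP_J\|_p^p$. ∎

## 4. Proof of Theorem A

Rescale so that $\hat F_k$ is supported where $|\xi-k|_\infty\le C_0$ and $|\eta-Q(\xi)|\le C_0$.

**Step 1: free solutions.** Let $f=\sum_{|k|_\infty\le N}f_k$, where $f_k\in L_p(\mathbb R^m;L_p(\mathcal M))$ has Fourier support in $|\xi-k|_\infty\le C_0$. We claim that
$$\Big(\int_0^1\|e(tQ(D))f\|_p^p\,dt\Big)^{1/p}\le E(N)N^{2/p}\Big(\sum_k\|f_k\|_p^p\Big)^{1/p}.\tag{3}$$
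By density, after enlarging $C_0$, we may assume that each $f_k$ is a finite sum of Schwartz functions times elements of $\mathcal M\cap L_1(\mathcal M)$.

For bounded sets $X,Y\subset\mathbb R^m$, let $T_{X,Y}g$ be the operator with kernel $1_X(x)\,\hat g(x-y)\,1_Y(y)$. It is a compression of an operator unitarily equivalent to multiplication by $g$. So $\|T_{X,Y}g\|_\infty\le\|g\|_\infty$. Also $\|T_{X,Y}g\|_2\le|Y|^{1/2}\|g\|_2$. By interpolation,
$$\|T_{X,Y}g\|_p\le|Y|^{1/p}\|g\|_p.\tag{4}$$

In the other direction, put
$$VA(z)=\iint_{X\times Y}A(x,y)\,e((x-y)\cdot z)\,dx\,dy.$$
Then $\|VA\|_\infty\le(|X||Y|)^{1/2}\|A\|_\infty$. Plancherel's theorem and Cauchy–Schwarz give $\|VA\|_2\le|Y|^{1/2}\|A\|_2$.

Write $Q(x-y)=Q(x)+Q(y)+x\cdot Hy$, where $H$ is invertible. Let $Y=H^{-1}[0,N)^m$. Let $X$ be a lattice cube of side comparable to $N$ that contains $Y+[-N-C_0,N+C_0]^m$. Interpolation gives $\|VA\|_p\lesssim N^{m(1-1/p)}\|A\|_p$.

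For $g=e(tQ(D))f$ we have $VT_{X,Y}g=|Y|\,g$. Therefore
$$\|g\|_p\lesssim N^{-m/p}\|T_{X,Y}g\|_p.\tag{5}$$

Up to unimodular factors in $x$ and $y$, the kernel of $T_{X,Y}g$ is $e(t\,x\cdot Hy)$ times that of $T_{X,Y}f$. The substitution $y\mapsto Hy$ is implemented by a unitary. So (5) and Theorem 2 bound the left side of (3) by
$$E(N)N^{2/p}\Big(N^{-m}\sum_{I,J}\|T_{I,J}f\|_p^p\Big)^{1/p}.$$
Here $I$ runs over the unit cubes of $X$, and $J$ over the $N^m$ preimages under $H$ of the unit cubes of $[0,N)^m$.

For fixed $(I,J)$, only $O(1)$ values of $k$ have $T_{I,J}f_k\neq0$. For fixed $(k,J)$, only $O(1)$ cubes $I$ do. By (4),
$$\sum_{I,J}\|T_{I,J}f\|_p^p\lesssim N^m\sum_k\|f_k\|_p^p .$$
This proves (3).

**Step 2: general $F_k$.** Put $G_k=(\partial_t-2\pi iQ(D))F_k$. Then $G_k$ is obtained from $F_k$ by the multiplier
$$2\pi i\,(\eta-Q(\xi))\,\chi\big(\xi-k,\ \eta-Q(\xi)\big),$$
where $\chi$ is a fixed smooth cutoff. This symbol is a fixed $C_c^\infty$ function composed with the affine map
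$$(\xi,\eta)\mapsto\big(\xi-k,\ \eta-Q(k)-\nabla Q(k)\cdot(\xi-k)\big).$$
The $L_1$ norm of its kernel is therefore independent of $k$, and $\|G_k\|_p\lesssim\|F_k\|_p$.

Let $F=\sum F_k$ and $G=\sum G_k$. Duhamel's formula reads
$$F(t)=e\big((t-t_0)Q(D)\big)F(t_0)+\int_{t_0}^te\big((t-s)Q(D)\big)G(s)\,ds.$$
By (3) and the inequalities of Minkowski and Hölder,
$$\int_{t_0}^{t_0+1}\|F(t)\|_p^p\,dt\lesssim E(N)^pN^2\sum_k\Big(\|F_k(t_0)\|_p^p+\int_{t_0}^{t_0+1}\|G_k(s)\|_p^p\,ds\Big).$$
Integrating over $t_0\in\mathbb R$ proves Theorem A. ∎

## 5. Local smoothing

The passage from the paraboloid to the cone follows Pramanik–Seeger [PS] and [BD1]. The application to waves follows Wolff [W].

**Proposition 3.** *Let $\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$, $p_n\le p<\infty$, $T\ge1$ and $\varepsilon>0$. For every action $\alpha$,*
$$\Big(\frac1T\int_{-T}^T\|e(t|D|)\psi(D)x\|_p^p\,dt\Big)^{1/p}\le C_{\psi,p,\varepsilon}\,T^{\sigma(p)+\varepsilon}\|x\|_p.\tag{6}$$

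*Proof.* We first treat translations acting on $f\in L_p(\mathbb R^n;L_p(\mathcal M))$, with $p=p_n$. This is the exponent of Theorem A for $m=n-1$, and $\sigma(p_n)=1/p_n$.

**Localization.** Fix a large integer $K$, depending on $\varepsilon$. We may assume $T=\delta^{-2}$, where $\delta=K^{-\ell}$ and $\ell\ge2$.

Write the spatial frequency as $\zeta=(\xi,\zeta_n)$ and the time frequency as $\zeta_0$. Use the linear coordinates
$$\xi,\qquad h=\zeta_0+\zeta_n,\qquad \eta=\zeta_0-\zeta_n.$$
In these coordinates the light cone is $h\eta=|\xi|^2$. After a finite partition of unity, rotations and dilations, we may assume that $\psi$ is supported within distance $K^{-2}/10$ of $(0,\frac12)$.

Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Partition $[-\frac12,\frac12)^m$ into cubes $\omega$ of side $\delta$, and let $(\phi_\omega)$ be an associated smooth partition of unity. Put
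$$\psi_\omega(\zeta)=\psi(\zeta)\,\phi_\omega\Big(\frac{\xi}{|\zeta|+\zeta_n}\Big),\qquad F_\omega=\chi(t/T)\,e(t|D|)\psi_\omega(D)f.$$
On the Fourier support of $F_\omega$ we have $|\zeta_0-|\zeta||\le\delta^2$. Hence, with constants independent of $K$,
$$|h-1|\le K^{-2},\qquad \operatorname{dist}(\xi/h,\omega)\lesssim\delta,\qquad \big|\eta-|\xi|^2/h\big|\lesssim\delta^2.$$

**Decoupling.** For a cube $\Omega$ in the successive $K$-adic subdivisions of $[-\frac12,\frac12)^m$, put $F_\Omega=\sum_{\omega\subset\Omega}F_\omega$. Suppose $\Omega$ has lower corner $v$ and side $\kappa\ge K\delta$. Consider the linear map
$$(\xi,h,\eta)\mapsto\Big(\frac{\xi-hv}\kappa,\ h,\ \frac{\eta-2v\cdot\xi+h|v|^2}{\kappa^2}\Big).$$
It sends $\xi/h$ to $(\xi/h-v)/\kappa$, and it divides $\eta-|\xi|^2/h$ by $\kappa^2$. Since $|h-1|\le K^{-2}$, it carries the Fourier supports belonging to the children $\Omega'$ of $\Omega$ into the sets
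$$|\xi-k/K|_\infty\le C_0/K,\qquad \big|\eta-|\xi|^2\big|\le C_0/K^2\qquad(k\in\{0,\dots,K-1\}^m),$$
with $C_0$ independent of $K$.

Make this change of variables, freeze the variable dual to $h$, apply Theorem A, and integrate in the frozen variable. This gives
$$\|F_\Omega\|_p\le E(K)K^{2/p}\Big(\sum_{\Omega'}\|F_{\Omega'}\|_p^p\Big)^{1/p}.$$
Choose $K$ so that $E(K)\le K^{2\varepsilon}$, and iterate $\ell$ times:
$$\Big\|\sum_\omega F_\omega\Big\|_p\le T^{1/p+\varepsilon}\Big(\sum_\omega\|F_\omega\|_p^p\Big)^{1/p}.\tag{7}$$

**Summation.** Each $\psi_\omega$ is supported in a sector of aperture $O(\delta)$. On that sector, $|\zeta|$ differs from a linear function by $\delta^2$ times a function that is uniformly smooth after the sector is rescaled to unit size. So the kernel of $e(t|D|)$, smoothly cut off to a slightly larger sector, has $L_1$ norm $O((1+\delta^2|t|)^{n+1})$. It follows that
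$$\|F_\omega\|_p\lesssim T^{1/p}\|\psi_\omega(D)f\|_p.$$

Moreover $\sum_\omega\|\psi_\omega(D)f\|_p^p\lesssim\|f\|_p^p$. This follows by interpolating between Plancherel's theorem and the uniform $L_1$ bound on the kernels $\check\psi_\omega$. Together with (7), these estimates prove (6) at $p=p_n$.

For $|t|\le T$, stationary phase shows that the kernel of $e(t|D|)\psi(D)$ has $L_1$ norm $O(T^{(n-1)/2})$. This is (6) for $p=\infty$. Since $\sigma$ is affine in $1/p$, interpolation gives all $p\ge p_n$.

**General actions.** We use Calderón's transference. Apply the estimate just proved to $f(y)=1_{|y|\le L}\,\alpha_yx$. For $|y|\le L-\sqrt L$ and $|t|\le T$,
$$\big(e(t|D|)\psi(D)f\big)(y)=\alpha_y\big(e(t|D|)\psi(D)x\big)+o(1)\qquad\text{in }L_p(\mathcal M),$$
uniformly as $L\to\infty$. This holds because, for fixed $T$, the kernels form a bounded set of Schwartz functions. Divide by $L^{n/p}$ and let $L\to\infty$. ∎

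**Proof of Theorem B.** Apply (6) to the action $y\mapsto\alpha_{y/\lambda}$, with $T=\lambda$. This gives
$$\|e(t|D|)\psi(D/\lambda)x\|_{L_p([-1,1];L_p(\mathcal M))}\lesssim\lambda^{\sigma(p)+\varepsilon}\|x\|_p.$$
The symbol $(1+|\zeta|^2)^{-s/2}$, smoothly cut off to $|\zeta|\approx\lambda$, has a kernel of $L_1$ norm $O(\lambda^{-s})$. Take $\varepsilon<s-\sigma(p)$ and sum over dyadic $\lambda\ge1$. The remaining low-frequency part has kernel $O((1+|y|)^{-n-1})$, uniformly for $|t|\le1$. ∎

**Proof of Corollary C.** Decompose
$$(1-|\zeta|^2)_+^\delta=\mu_0(\zeta)+\sum_{j\ge1}2^{-j\delta}\mu_j(\zeta),\qquad \mu_j(\zeta)=\phi_j\big(2^j(1-|\zeta|)\big).$$
Here $\mu_0\in C_c^\infty$ is real and radial. The $\phi_j$ are real and form a bounded set in $C_c^\infty(\mathbb R)$. For $j\ge1$, $\mu_j$ is supported in $\frac12\le|\zeta|\le1$. All these multipliers preserve self-adjointness.

The kernel of $\mu_0$ is dominated by a multiple of the Poisson kernel, so
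$$\pm\mu_0(D/R)x\le Ce^{-|D|/R}|x|.$$
The maximal theorem of Junge and Xu [JX] states that, for $p>1$, the orbit of a positive $y\in L_p$ under a symmetric Markov semigroup has a common majorant of norm $O_p(\|y\|_p)$. This provides a majorant $a_0$ for the $\mu_0$ term.

Now let $j\ge1$. Choose $\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ equal to $1$ on $\frac12\le|\zeta|\le2$. For $\lambda\in2^{\mathbb Z}$ put
$$x_\lambda=\psi(D/\lambda)x,\qquad y_\lambda(t)=e(t|D|/\lambda)\,\psi(D/\lambda)x_\lambda.$$
For $\lambda\le R\le2\lambda$, one-dimensional Fourier inversion gives
$$\mu_j(D/R)x=\int k_{j,R}(t)\,y_\lambda(t)\,dt,\qquad |k_{j,R}(t)|\le w_j(t):=C2^{-j}(1+2^{-j}|t|)^{-n-2}.$$
The left side is self-adjoint, so taking real parts yields
$$\pm\mu_j(D/R)x\le a_{j,\lambda}:=\int w_j(t)\big(|\operatorname{Re}y_\lambda(t)|+|\operatorname{Im}y_\lambda(t)|\big)\,dt.$$
Applying (6) with $T=2^j,2^{j+1},\dots$ gives $\|a_{j,\lambda}\|_p\lesssim2^{j(\sigma(p)+\varepsilon)}\|x_\lambda\|_p$.

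Put $a_j=(\sum_\lambda a_{j,\lambda}^p)^{1/p}$. By operator monotonicity of $t^{1/p}$, we have $a_j\ge a_{j,\lambda}$ for every $\lambda$. Interpolation between $2$ and $\infty$ gives $\sum_\lambda\|x_\lambda\|_p^p\lesssim\|x\|_p^p$. Hence $\|a_j\|_p\lesssim2^{j(\sigma(p)+\varepsilon)}\|x\|_p$.

For small $\varepsilon$, the operator $a=a_0+\sum_{j\ge1}2^{-j\delta}a_j$ is the required majorant. The $L_{p'}$ bound follows by duality. ∎

## 6. Proof of Theorem D

Write $\mathcal A=L_\infty(\mathbb B)\bar\otimes\mathcal M$ and $u(t)=e^{it\Delta}f$.

**Convergence for $s>1/2$.** This is the argument of Sjölin and Vega [Sj, V]. Put $\beta=s/2+1/4$, so that $\beta>1/2$. Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. The scalar Kato smoothing estimate gives
$$\|\chi(t)u\|_{L_2(\mathbb B;H^\beta_t)}\lesssim\|f\|_{H^s}.$$
As an estimate between Hilbert spaces, it extends to $L_2(\mathcal M)$-valued data.

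Let $w$ be the Fourier transform of $\chi u$ in $t$. Then
$$b=\int(1+r^2)^\beta\,w(r)^*w(r)\,dr\in L_1(\mathcal A).$$
For small $t$, the operator Cauchy–Schwarz inequality gives
$$|u(t)-f|^2\le\Big(\int\frac{|e(tr)-1|^2}{(1+r^2)^{\beta}}\,dr\Big)\,b .$$
The scalar factor tends to $0$ with $t$. The projections $1_{[0,L]}(b)$, for large $L$, therefore give the convergence.

**Divergence for $s<1/2$.** We may assume $s\ge0$. For $\lambda=2,4,8,\dots$, give the matrix algebra $M_\lambda$ its normalized trace, and put
$$f_\lambda(x)=e^{-|x|^2/2}\sum_{j,k=1}^\lambda e^{i\sqrt{\lambda j}\,x_1+i\sqrt{\lambda k}\,x_2}\,e_{jk}.$$
Then $\|f_\lambda\|_{H^s}\lesssim\lambda^{1/2+s}$.

Let $g_t(y)=(1+2it)^{-1/2}\exp(-y^2/(2+4it))$ be the evolution of the one-dimensional Gaussian. By Galilean invariance, the solution with data $f_\lambda$ is the rank-one matrix
$$u_\lambda(x,t)=a(x_1,t)\,a(x_2,t)^{\mathsf T}\prod_{d\ge3}g_t(x_d),$$
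where the vector $a(y,t)\in\mathbb C^\lambda$ has entries
$$a(y,t)_j=e^{i\sqrt{\lambda j}\,y-it\lambda j}\,g_t\big(y-2t\sqrt{\lambda j}\big).$$

Consider the times $t_l=2\pi l/\lambda^2$, for $1\le l\le\lambda$, and let $|y|\le1$. Every entry of $a(y,t_l)$ has modulus comparable to $1$, so $\|a(y,t_l)\|^2\approx\lambda$.

Up to unimodular row factors, the matrix $(a(y,t_l)_j)_{j,l}$ is the entrywise product of the Fourier matrix $(e(-jl/\lambda))_{j,l}$ with
$$g_{t_l}\Big(y-4\pi\frac l\lambda\sqrt{\frac j\lambda}\Big)=\sum_{r\ge0}\frac{g_{t_l}^{(r)}(y)}{r!}\Big(-\frac{4\pi l}\lambda\Big)^r\Big(\frac j\lambda\Big)^{r/2}.$$
Each term is a function of $l$ times a function of $j$. The functions $g_t$, for $0\le t\le\pi$, are entire and locally uniformly bounded. By Cauchy's estimates, the sup norms of the terms have sum $O(1)$. So the matrix $(a(y,t_l)_j)_{j,l}$ has operator norm $O(\sqrt\lambda)$.

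Let $P\in M_\lambda$ be a projection with $\operatorname{rank}(1-P)\le c\lambda$. For $x\in\mathbb B$, the norm bound gives
$$\frac1\lambda\sum_l\Big(\|(1-P)a(x_1,t_l)\|^2+\|(1-P)\overline{a(x_2,t_l)}\|^2\Big)\lesssim c\lambda.$$
Fix a small absolute constant $c$. Then for some $l$, both $Pa(x_1,t_l)$ and $P\overline{a(x_2,t_l)}$ have norm comparable to $\sqrt\lambda$. Thus
$$\max_l\|Pu_\lambda(x,t_l)P\|\gtrsim\lambda.\tag{8}$$

Now take $\mathcal M=\bigoplus_\lambda M_\lambda$, with the sum of the normalized traces. Choose $\kappa$ with $\frac12+s<\kappa<1$, and put $f=\bigoplus_\lambda\lambda^{-\kappa}f_\lambda$. Then $f\in H^s$.

Let $P=(P_\lambda(x))\in\mathcal A$ be any projection such that $1-P$ has trace less than $c|\mathbb B|$. For each $\lambda$, we have $\operatorname{rank}(1-P_\lambda(x))\le c\lambda$ on a set of positive measure. There are finitely many $l$, so by (8) some $t_l\le2\pi/\lambda$ satisfies $\|Pu(t_l)P\|_\infty\gtrsim\lambda^{1-\kappa}$. Therefore
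$$\limsup_{t\to0}\|Pu(t)P\|_\infty=\infty.$$

If $u(t)\to f$ b.a.u., we could choose such a $P$ with $\|P(u(t)-f)P\|_\infty\to0$. After intersecting it with a spectral projection of $|f|$, we could also make $PfP$ bounded. This is a contradiction. ∎
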